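# Induced Ramsey properties of random graphs at all densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a graph with $h$ vertices and at least two edges, and let $R$ be its ordinary $r$-colour Ramsey number. We prove that if $p\le 1/2$ and $N\ge 2^{25}h^3r^2R^4\,\mathrm e^{ph}(2r/p)^{m_2(H)}$, then with probability $1-\exp(-\Omega(pN^2/R))$ every $r$-colouring of the edges of $G(N,p)$ contains a monochromatic induced copy of $H$. None of the parameters is assumed fixed. A version for all $p\in(0,1)$ determines, up to an absolute constant power, how large $N$ must be, simultaneously for all $H$, $r$ and $p$. We deduce improved bounds on induced Ramsey numbers and Folkman numbers. The proof is a short entropy argument, uses no containers, and also applies to hypergraphs.

## 1. Introduction

Write $G\to_{\rm ind}(H)_r$ if every $r$-colouring of $E(G)$ contains a monochromatic copy of $H$ that is induced in $G$. The least order of such a graph $G$ is $R_{\rm ind}(H;r)$. The ordinary Ramsey number is $R(H;r)$, and $h\le R(H;r)\le r^{rh}$ when $H$ has $h$ vertices.

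For an $s$-uniform hypergraph $F$, let $\overline F$ be its complement and let $e_F(U)$ be the number of edges inside $U\subseteq V(F)$. Put $m(F)=\max_{U\neq\emptyset}e_F(U)/|U|$. Let $m_s(F)$ be the least non-negative number such that
$$e_F(U)\le 1+m_s(F)\,(|U|-s)\qquad\text{whenever }|U|\ge s. \tag{1}$$
For a graph with at least two edges, $m_2$ is the usual maximum 2-density. Logarithms are natural.

### 1.1 Previous results

**Fixed $H$ and $r$.** Rödl and Ruciński [19] proved that $G(N,p)$ is Ramsey for $H$ with high probability when $p\ge C(H,r)N^{-1/m_2(H)}$. This order of magnitude is optimal when $H$ contains a cycle.

**Growing $H$, non-induced copies.** Quantitative versions for cliques are due to Rödl, Ruciński and Schacht [20] and to Balogh and Samotij [3]. There $p$ exceeds $N^{-1/m_2}$ by a power of $R=R(K_h;r)$, so they need $Np^{m_2}\ge R^{\Omega(h)}$. For two colours and bounded-degree $H$ with $m_2(H)\ge1$ and up to $cN$ vertices, Campos, Dahia, Marciano and Mota [5] recently showed that $p\ge CN^{-1/m_2(H)}\log^2N$ suffices. They use the container lemma of Campos and Cheng [4].

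**Induced copies, $p=1/2$.** Aragão, Campos, Dahia, Filipe and Marciano [2] proved that $G(N,1/2)\to_{\rm ind}(H)_r$ with high probability when $N\ge r^{Crh}$; their proof takes $C=1500$. Nenadov [17] extended the resulting two-colour bound on $R_{\rm ind}$ to the off-diagonal case, using a different host graph.

**Induced copies, sparse hosts.** Building on [2], Carenini [6] proved the following. Fix $\eta>0$ and a graph $H$ with at least two edges and no isolated vertices. Then $G(N,p)\to_{\rm ind}(H)_r$ with high probability if
$$N\ge r^{C(H,\eta)r}\qquad\text{and}\qquad N^{-1/m_2(H)+\eta}\le p\le 1/2. \tag{2}$$

### 1.2 New results

**Theorem 1.** *Let $H$ be a graph with $h$ vertices and at least two edges. Let $r\ge2$, $R=R(H;r)$ and $0<p\le1/2$. If*
$$N\ \ge\ 2^{25}\,h^3r^2R^4\,\mathrm e^{ph}\,(2r/p)^{m_2(H)},$$
*then $G(N,p)\to_{\rm ind}(H)_r$ with probability at least $1-\exp(-2^{-12}pN^2/R)$.*

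In particular, for an **absolute** constant $C$, it suffices that
$$Np^{m_2(H)}\ge r^{Ch}R(H;r)^4 .$$

Theorem 1 contains Carenini's theorem. Indeed, (2) gives $Np^{m_2(H)}\ge N^{\eta/2}$ and $pN^2\ge N^\eta$, because $m_2(H)\ge1/2$. Theorem 1 also removes the loss $N^\eta$, replaces $r^{Cr}$ by a power of the actual Ramsey number of $H$, and allows $H$ to grow with $N$. It contains the 1-statement of [19] and the bound of [2] as well.

For fixed $H$ and $r$ and small $p$, the loss $N^\eta$ alone can be removed by standard methods. What is new is the explicit bound, uniform in all parameters.

For cliques the failure probability is optimal up to the constant $2^{-12}$. The graph $G(N,p)$ is $(R-1)$-partite with probability at least $\exp(-2pN^2/R)$, and it is then not Ramsey for $K_h$.

The restriction $p\le 1/2$ can also be removed. The following is our general theorem.

**Theorem 2.** *Let $s\ge2$, and let $H$ be an $s$-uniform hypergraph with $h$ vertices and at least two edges. Let $r\ge 2$, $R=R(H;r)$ and $0<p<1$. Put*
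$$q=1-p,\qquad a=\frac p{2r},\qquad b=q\Big(1-\frac p2\Big),\qquad \lambda=a^{-m_s(H)}\,b^{-m_s(\overline H)}.$$
*If*
$$N\ \ge\ 2^{17}s4^s\,h^{s+1}r^2R^{2s}q^{-2}\lambda, \tag{3}$$
*then the binomial random $s$-uniform hypergraph satisfies*
$$\mathbb P\big(G^{(s)}(N,p)\not\to_{\rm ind}(H)_r\big)\le\exp\left(-\frac{pq}{96\cdot2^sR^{s-1}}\binom Ns\right).$$

There are two obvious obstructions to $G(N,p)\to_{\rm ind}(H)_r$. The order $N$ may be smaller than $R(H;r)$, or $G(N,p)$ may contain no induced copy of $H$. Up to an absolute constant power, these are the only obstructions.

**Theorem 3.** *Let $H$ be any graph with at least two edges, let $r\ge2$ and $0<p<1$, and put*
$$Q=R(H;r)\,p^{-m(H)}(1-p)^{-m(\overline H)}.$$
*The probability that $G(N,p)\to_{\rm ind}(H)_r$ is at least $1-\mathrm e^{-N}$ if $N\ge Q^{45}$, and at most $N^{-2}$ if $N\le Q^{1/5}$.*

For fixed $H$ we obtain a two-sided window for $p$.

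**Corollary 4.** *Let $H$ be a graph with two adjacent edges.*

*(a) There is a constant $C_H$ with the following property. Let $r\ge2$ and $K=C_Hr^{m_2(H)+2}R(H;r)^4$. If*
$$(K/N)^{1/m_2(H)}\le p\le 1-(K/N)^{1/(m_2(\overline H)+2)},$$
*then $G(N,p)\to_{\rm ind}(H)_r$ with probability at least $1-\mathrm e^{-N}$.*

*(b) Let $\kappa(H,r)$ be the infimum of those $\kappa$ for which $G(N,\kappa N^{-1/m_2(H)})\to_{\rm ind}(H)_r$ with high probability as $N\to\infty$. If $H$ contains a cycle and is complete or bipartite, then $\kappa(H,r)=R(H;r)^{\Theta_H(1)}$ as $r\to\infty$.*

For bipartite $H$ the number $K$ is polynomial in $r$. So (a) allows $N^{\Omega(1)}$ colours, whereas (2) allows $O(\log N/\log\log N)$.

The upper end of the window is close to the truth. If $H$ is not complete and $1-p\ll N^{-1/m(\overline H)}$, then with high probability there is no induced copy of $H$. Also $m_2(\overline H)+2\le m(\overline H)+3$, by (9) below.

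Finally, let $f(k;r)$ be the Folkman number. This is the least order of a $K_{k+1}$-free graph in which every $r$-edge-colouring has a monochromatic $K_k$.

**Corollary 5.** *Let $r\ge2$, and let $H$ have $h$ vertices and at least two edges.*

*(a) If $H$ is a graph, then $R_{\rm ind}(H;r)\le R(H;r)^4\,r^{O(h)}\le r^{(4r+O(1))h}$.*

*(b) If $H$ is a graph of maximum degree $\Delta$, then $R_{\rm ind}(H;r)\le C(\Delta,r)\,h^{\Delta/2+8}$.*

*(c) If $H$ is $s$-uniform, then $R_{\rm ind}(H;r)\le R(H;r)^{2s}\,r^{O_s(h^{s-1})}$.*

*(d) For $k\ge3$, we have $f(k;r)\le R(K_k;r)^{O(k)}\le r^{O(rk^2)}$.*

The best earlier bounds that I know of are:

- for (a), $r^{Crh}$ with a large constant $C$ [2];
- for (b), $O_\Delta(h^{2\Delta+8})$ for two colours, due to Conlon, Fox and Zhao [10];
- for (c), a power of $R(H;r)$ whose exponent grows with $H$, due to Conlon, Dellamonica, La Fleur, Rödl and Schacht [9];
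- for (d), $r^{O(rk^3)}$, due to Balogh and Samotij [3].

### 1.3 Method

Suppose that the random graph has a bad colouring with probability that is not too small. Condition on this event and regard the colouring as a random array. Now reveal the array on all pairs that meet a small random set of vertices.

This reveals little about which of the other pairs are edges. However, for a suitable size of the revealed set, it makes the entries inside a second, smaller random vertex set nearly independent. Ramsey's theorem and a Janson-type inequality show that independent entries almost always create a monochromatic induced $H$. This gives a contradiction.

Conditioning to reduce correlations is the idea of the pinning lemma, also called correlation rounding [8, 16, 18]. Kozma and Samotij [15] used it for lower tails in random graphs. Conditioning on all entries that meet auxiliary vertices is familiar from proofs of the Aldous–Hoover theorem [1]. The sampling in Lemma 7 is the standard supersaturation argument, which is also used in [6]. The deduction of Corollary 5(d) from a random Ramsey theorem follows [20].

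Apart from elementary information theory, the only outside input to Theorem 2 is Talagrand's inequality.

## 2. Entropy

All random variables take finitely many values. We write $\operatorname{Ent}$ for Shannon entropy, $\mathrm I$ for mutual information, $D$ for relative entropy and $\mathcal L(X)$ for the law of $X$. We write $d(x\|p)$ for the relative entropy of $\mathrm{Bernoulli}(x)$ with respect to $\mathrm{Bernoulli}(p)$. We use the chain rules (see [11]) and the following facts.

**(E1)** If $\mu$ is supported on $\mathcal A$, then $D(\mu\|\nu)\ge-\log\nu(\mathcal A)$. Equality holds when $\mu=\nu(\cdot\mid\mathcal A)$.

**(E2)** Let $\mu$ have marginals $\mu_i$. Then
$$D\Big(\mu\,\Big\|\bigotimes_i\mu_i\Big)=\sum_i\operatorname{Ent}(\mu_i)-\operatorname{Ent}(\mu),$$
and $D(\mu\|\bigotimes_i\nu_i)\ge\sum_iD(\mu_i\|\nu_i)$ for every product measure $\bigotimes_i\nu_i$.

**(E3)** If $q=1-p$ and $|x-p|\ge pq/2$, then $d(x\|p)\ge pq/12$.

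To check (E3), note that $x\mapsto d(x\|p)$ and its derivative vanish at $p$, and that its second derivative is $1/(x(1-x))$. For $|x-p|\le pq/2$ we have $x(1-x)\le3pq/2$. Hence
$$d(p\pm pq/2\,\|\,p)\ge\frac12\cdot\frac2{3pq}\cdot\frac{p^2q^2}4=\frac{pq}{12},$$
and convexity gives the claim.

In Sections 3 and 4 we use the notation of Theorem 2 and the following terms.

An *array* on a vertex set $V$ is a map $y:\binom Vs\to\{0,1,\dots,r\}$. It encodes an edge-coloured hypergraph, with $0$ meaning "non-edge". It is *$H$-free* if this coloured hypergraph has no monochromatic induced copy of $H$. The restriction of an $H$-free array to a subset of $V$ is $H$-free.

A distribution $\rho$ on $\{0,\dots,r\}$ is *balanced* if
$$\big|\rho(\{1,\dots,r\})-p\big|<pq/2 .$$
In that case $\rho(0)\ge b$, and $\rho(i)\ge a$ for some colour $i\ge1$.

## 3. Arrays with independent entries

We need a Janson-type inequality for events that are not monotone. Let $\xi=(\xi_e)_{e\in T}$ be a finite family of independent random variables. A *pattern* $F$ is an event that prescribes the values of $\xi_e$ for all $e$ in a non-empty set $S_F\subseteq T$.

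**Lemma 6.** *Let $\nu$ be a probability distribution on a finite family of patterns, each of positive probability, and put*
$$\Lambda=\sum_{F,F'}\nu(F)\nu(F')\,|S_F\cap S_{F'}|\,\frac{\mathbb P(F\cap F')}{\mathbb P(F)\mathbb P(F')}.$$
*Then the probability that none of the patterns occurs is at most $\exp(-1/(4\Lambda))$.*

*Proof.* Let $\mathcal A$ be the set of outcomes in which no pattern occurs. We may assume that it is non-empty. Talagrand's convex distance inequality [21] states that
$$\mathbb P(\mathcal A)\,\mathbb E\exp\big(\delta(\xi)^2/4\big)\le1,\qquad\text{where}\quad \delta(y)=\sup_{\alpha\ge0,\ \|\alpha\|_2\le1}\ \min_{y'\in\mathcal A}\sum_{e:\,y_e\ne y'_e}\alpha_e .$$
Put
$$w_F(y)=\frac{\nu(F)\mathbf 1_F(y)}{\mathbb P(F)},\qquad \ell_e(y)=\sum_{F:\,e\in S_F}w_F(y).$$
Then $\mathbb E\sum_Fw_F(\xi)=1$ and $\mathbb E\|\ell(\xi)\|_2^2=\Lambda$.

If $F$ occurs in $y$ and $y'\in\mathcal A$, then $y$ and $y'$ differ somewhere on $S_F$. So every $y'\in\mathcal A$ satisfies $\sum_{e:\,y_e\ne y_e'}\ell_e(y)\ge\sum_Fw_F(y)$. Therefore
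$$\sum_Fw_F(y)\le\delta(y)\,\|\ell(y)\|_2 .$$
Taking expectations and applying Cauchy–Schwarz gives $1\le\Lambda\,\mathbb E\,\delta(\xi)^2$. By Talagrand's and Jensen's inequalities,
$$\mathbb P(\mathcal A)\le\exp\big(-\mathbb E\,\delta(\xi)^2/4\big)\le\exp(-1/(4\Lambda)).\qquad\blacksquare$$

From now until the end of Section 4, set
$$n=\lceil2Rh\lambda\rceil,\qquad\beta=\frac1{2^sR^{s-1}},\qquad\gamma=\frac{ab}{12(2Rh)^s}. \tag{4}$$
Note that $\lambda\ge1$ and $R\ge h>s$.

**Lemma 7.** *Let $\xi$ be a random array on an $n$-element set $B$, with independent entries. Suppose that at most $\beta\binom ns$ entries have an unbalanced distribution. Then*
$$\mathbb P(\xi\text{ is }H\text{-free})\le\exp(-\gamma n^s).$$

*Proof.* Call $e\in\binom Bs$ balanced if $\mathcal L(\xi_e)$ is balanced. For each balanced $e$, fix a colour $c(e)\ge1$ with $\mathbb P(\xi_e=c(e))\ge a$.

Let $S$ be a uniformly random $2R$-element subset of $B$. The expected number of unbalanced $s$-subsets of $S$ is at most $\beta\binom{2R}s\le R/2$. So with probability at least $1/2$ there are at most $R$ of them. Condition on this event.

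Deleting one vertex from each unbalanced $s$-subset leaves at least $R$ vertices, all of whose $s$-subsets are balanced. By the definition of $R$, there is an injection $\varphi:V(H)\to S$ such that all $s$-subsets of its image are balanced and $c$ is constant on the images of the edges of $H$. Fix one such $\varphi$ for each $S$, and let $\nu$ be the law of $\varphi$. With $\sigma=2R/n$, every $W\subseteq B$ satisfies
$$\nu(W\subseteq\operatorname{im}\varphi)\le2\sigma^{|W|}. \tag{5}$$

Associate with $\varphi$ a pattern $F_\varphi$ on the $s$-subsets of $\operatorname{im}\varphi$. It requires $\xi_e=c(e)$ when $e$ is the image of an edge of $H$, and $\xi_e=0$ otherwise. If $F_\varphi$ occurs, then $\xi$ is not $H$-free.

Fix $\varphi$, and suppose that $\operatorname{im}\varphi\cap\operatorname{im}\varphi'=\varphi(U)$. The two patterns share $\binom{|U|}s$ entries, so they contribute to $\Lambda$ only if $|U|\ge s$. If they disagree on a shared entry, then $\mathbb P(F_\varphi\cap F_{\varphi'})=0$. Otherwise independence and (1) give
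$$\frac{\mathbb P(F_\varphi\cap F_{\varphi'})}{\mathbb P(F_\varphi)\mathbb P(F_{\varphi'})}\le a^{-e_H(U)}\,b^{-e_{\overline H}(U)}\le\frac{\lambda^{|U|-s}}{ab}.$$
Sum over $\varphi'$ using (5), and then average over $\varphi$. Since $\sigma\lambda\le1/h$, we obtain
$$\Lambda\le\frac2{ab}\sum_{u=s}^h\binom hu\binom us\sigma^u\lambda^{u-s}=\frac{2\sigma^s}{ab}\binom hs(1+\sigma\lambda)^{h-s}\le\frac{3(h\sigma)^s}{ab}=\frac1{4\gamma n^s}.$$
Lemma 6 completes the proof. $\blacksquare$

## 4. Pinning vertices

Let $E=\binom{[N]}s$. Let $P$ be the law of $G^{(s)}(N,p)$, viewed as a product measure on $\{0,1\}^E$. Given a random array $Y$ on $[N]$ and sets $A,B\subseteq[N]$, put
$$X_e=\mathbf 1[Y_e\ne0],\qquad E_A=\{e\in E:e\cap A\ne\emptyset\},$$
$$Z_A=(Y_e)_{e\in E_A},\qquad Y_B=(Y_e)_{e\in\binom Bs}.$$
The next lemma makes no assumption on how the colours depend on the underlying hypergraph $X=(X_e)_{e\in E}$.

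**Lemma 8.** *Let $k$ be a positive integer, and suppose that*
$$D(\mathcal L(X)\|P)\le\frac{\beta pq}{96}|E|\qquad\text{and}\qquad N\ge\frac{192\,skn\log r}{\beta q}. \tag{6}$$
*Then there are disjoint sets $A,B\subseteq[N]$ with $|B|=n$, and a value $z$ of $Z_A$ of positive probability, such that $\mu=\mathcal L(Y_B\mid Z_A=z)$ has the following properties.*

*(i) At most $\beta\binom ns$ of its marginals $\mu_e$ are unbalanced.*

*(ii) $D(\mu\|\bigotimes_e\mu_e)\le 3pn^s(\log r)/k$.*

*Proof.* Put $\varepsilon=\beta pq/96$, and let $\bar p$ be the average of $\mathbb P(X_e=1)$ over $e\in E$. By (E2) and convexity, $d(\bar p\|p)\le\varepsilon<pq/12$. So (E3) gives $\bar p\le2p$.

For $e$ disjoint from $A$, let $\pi^A_e=\mathbb P(X_e=1\mid Z_A)$. For an integer $0\le t\le kn$, define
$$L(t)=\operatorname*{avg}_{A,e}\ \mathbb E\,d(\pi_e^A\|p),\qquad J(t)=\operatorname*{avg}_{A,e}\ \mathrm I(Y_e;Z_A).$$
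Both averages are over all pairs $(A,e)$ with $|A|=t$ and $e\in E\setminus E_A$. In such an average, $e$ is uniformly distributed on $E$. Note also that $kn\le N/(2s)$, by (6).

**Step 1: $Z_A$ reveals little about the other edges.** We claim that
$$L(t)\le\beta pq/24\qquad\text{for all }0\le t\le kn. \tag{7}$$
Fix $A$ with $|A|=t$. Let $X'$ and $X''$ be the restrictions of $X$ to $E_A$ and $E\setminus E_A$, and let $P''$ be the marginal of $P$ on $E\setminus E_A$. By (E2), and because $X'$ is a function of $Z_A$,
$$\begin{aligned}\sum_{e\notin E_A}\mathbb E\,d(\pi^A_e\|p)&\le\mathbb E\,D\big(\mathcal L(X''\mid Z_A)\,\|\,P''\big)\\&=\mathbb E\,D\big(\mathcal L(X''\mid X')\,\|\,P''\big)+\mathrm I(X'';Z_A\mid X').\end{aligned}$$
By the chain rule, the first term is at most $D(\mathcal L(X)\|P)\le\varepsilon|E|$.

Given $X'$, the variable $Z_A$ is determined by the colours of the edges present in $X'$. So the second term is at most
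$$\operatorname{Ent}(Z_A\mid X')\le\log r\sum_{e\in E_A}\mathbb P(X_e=1).$$

A fixed $e$ meets a uniformly random $t$-set with probability at most $st/N\le1/2$. Hence the last bound has average at most $2p|E|(st/N)\log r$ over $A$. For the same reason, $|E\setminus E_A|=\binom{N-t}s\ge|E|/2$. Using (6), we conclude that
$$L(t)\le2\varepsilon+\frac{4pst\log r}N\le\frac{\beta pq}{48}+\frac{\beta pq}{48}.$$
This proves (7).

**Step 2: at some sample size, the information grows slowly.** Since $X_e$ is a function of $Y_e$,
$$\mathrm I(Y_e;Z_A)=\mathrm I(X_e;Z_A)+\mathrm I(Y_e;Z_A\mid X_e).$$
The first term equals $\mathbb E\,d(\pi_e^A\|p)-d(\mathbb P(X_e=1)\|p)$, which is at most $\mathbb E\,d(\pi_e^A\|p)$. The second is at most $\operatorname{Ent}(Y_e\mid X_e)\le\mathbb P(X_e=1)\log r$. Therefore
$$0\le J(t)\le L(t)+2p\log r\le3p\log r\qquad(0\le t\le kn).$$
Put $g=n-s$. By telescoping, there is $t\in\{0,g,\dots,(k-1)g\}$ such that
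$$J(t+g)-J(t)\le\frac{3p\log r}k. \tag{8}$$
Fix this $t$.

**Step 3: at this sample size, the entries are nearly independent.** Let $A$ and $B$ be disjoint sets with $|A|=t$ and $|B|=n$, and let $e\in\binom Bs$. Every other $s$-subset of $B$ meets $B\setminus e$. So $Z_{A\cup(B\setminus e)}$ determines $Z_A$ and all entries of $Y_B$ other than $Y_e$. By the chain rule, and because conditioning does not increase entropy,
$$\operatorname{Ent}(Y_B\mid Z_A)\ge\sum_{e\in\binom Bs}\operatorname{Ent}\big(Y_e\mid Z_{A\cup(B\setminus e)}\big).$$
Write $\mu=\mathcal L(Y_B\mid Z_A=z)$, where $z$ is distributed as $Z_A$. By (E2),
$$\begin{aligned}\mathbb E_z\,D\Big(\mu\,\Big\|\bigotimes_e\mu_e\Big)&=\sum_{e\in\binom Bs}\operatorname{Ent}(Y_e\mid Z_A)-\operatorname{Ent}(Y_B\mid Z_A)\\&\le\sum_{e\in\binom Bs}\Big[\mathrm I\big(Y_e;Z_{A\cup(B\setminus e)}\big)-\mathrm I(Y_e;Z_A)\Big].\end{aligned}$$

Now choose $(A,B)$ uniformly at random, and then choose $e$ uniformly from $\binom Bs$. The pairs $(A,e)$ and $(A\cup(B\setminus e),e)$ are uniformly distributed over the pairs that define $J(t)$ and $J(t+g)$, respectively. By (8),
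$$\mathbb E_{A,B,z}\,D\Big(\mu\,\Big\|\bigotimes_e\mu_e\Big)\le\binom ns\frac{3p\log r}k\le\frac12\cdot\frac{3pn^s\log r}k .$$

By (E3) and (7), the expected proportion of unbalanced marginals of $\mu$ is at most $12L(t)/(pq)\le\beta/2$. So (i) holds with probability at least $1/2$. Relative entropy is non-negative, so its conditional expectation given (i) is at most $3pn^s(\log r)/k$. Hence some triple $(A,B,z)$ satisfies both (i) and (ii). $\blacksquare$

**Proof of Theorem 2.** Let $\mathcal B$ be the event that $G^{(s)}(N,p)\not\to_{\rm ind}(H)_r$. Suppose for a contradiction that
$$P(\mathcal B)>\exp(-\beta pq|E|/96).$$
For each hypergraph in $\mathcal B$, fix an $r$-colouring with no monochromatic induced $H$. Sample $X$ from $P(\cdot\mid\mathcal B)$, and let $Y$ be the array that encodes $X$ with its colouring. Then $Y$ is always $H$-free. By (E1), the first condition in (6) holds.

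Take $k=\lceil4p(\log r)/\gamma\rceil$. Since $ab\ge pq/(4r)$, we have $k\le200\,r(\log r)(2Rh)^s/q$. Also $n\le3Rh\lambda$. Thus
$$\frac{192\,skn\log r}{\beta q}\le115200\,s4^s\,h^{s+1}\,r(\log r)^2R^{2s}q^{-2}\lambda\le N,$$
by (3) and the inequality $(\log r)^2\le r$. So the second condition in (6) holds too.

Let $\mu$ be given by Lemma 8. It is supported on $H$-free arrays. By (i) and Lemma 7, the product measure $\bigotimes_e\mu_e$ gives the set of $H$-free arrays probability at most $\exp(-\gamma n^s)$. Now (E1) and (ii) give
$$\gamma n^s\le D\Big(\mu\,\Big\|\bigotimes_e\mu_e\Big)\le\frac{3pn^s\log r}k\le\frac34\gamma n^s,$$
a contradiction. $\blacksquare$

## 5. Consequences

Every graph $F$ on $h$ vertices satisfies
$$m_2(F)\le\frac{h+1}2,\qquad m_2(F)\le3m(F),\qquad m_2(F)\le m(F)+1. \tag{9}$$
Indeed, if $u\ge3$ and $0\le x\le\binom u2$, then $\frac{x-1}{u-2}$ is at most each of $\frac{u+1}2$, $\frac{3x}u$ and $\frac xu+1$.

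For $s=2$, Theorem 2 says that the condition
$$N\ge2^{22}h^3r^2R^4\,q^{-2}\,(2r/p)^{m_2(H)}\,b^{-m_2(\overline H)} \tag{10}$$
gives failure probability at most
$$\exp\Big(-\frac{pq}{384R}\binom N2\Big)\le\exp\big(-2^{-11}pqN^2/R\big). \tag{11}$$

**Proof of Theorem 1.** The function $\log b$ is concave in $p$. It equals $0$ at $p=0$ and $\log(3/8)>-1$ at $p=1/2$. So $b\ge\mathrm e^{-2p}$ for $p\le1/2$. By (9),
$$q^{-2}b^{-m_2(\overline H)}\le4\mathrm e^{p(h+1)}\le8\mathrm e^{ph}.$$
Hence (10) holds, and (11) with $q\ge1/2$ gives the stated probability. $\blacksquare$

**Proof of Theorem 3.** Write $R=R(H;r)$, $m=m(H)$ and $\bar m=m(\overline H)$. Then $m\ge1/2$ and $3\le h\le R\le Q$.

A colouring in which all edges have different colours contains no monochromatic $H$, so $r\le R^2$. Let $U$ attain the maximum defining $m$; then $|U|\ge2$. A uniformly random $r$-colouring of $K_R$ always contains a monochromatic $H[U]$, so $R^{|U|}r^{1-e_H(U)}\ge1$. It follows that $r^m\le Rr^{1/|U|}\le R^2$. By (9), we get $(2r)^{m_2(H)}\le r^{6m}\le R^{12}$, and so
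$$h^3r^2R^4(2r)^{m_2(H)}\le R^{23}. \tag{12}$$

Suppose that $N\ge Q^{45}$. Then $N\ge2^{24}Q^{29}$. There are three cases.

- *$H$ is not complete.* Then $\bar m\ge1/2$. Since $b\ge q^{3/2}$, we have $q^{-2}b^{-m_2(\overline H)}\le q^{-9\bar m}$. The right side of (10) is at most $2^{22}R^{23}p^{-3m}q^{-9\bar m}\le2^{22}Q^{23}$.
- *$H$ is complete and $p\le1/2$.* Then $m_2(\overline H)=0$, and the right side of (10) is at most $2^{24}Q^{23}$.
- *$H$ is complete and $p>1/2$.* The property is monotone, so it suffices to apply Theorem 2 at density $1/2$. There the right side of (10) is at most $2^{24}R^{23}2^{3m}\le2^{24}R^{29}$.

In each case (10) holds at the density used, and at that density $pq/R\ge Q^{-2}/2$. So the bound (11) is at most $\mathrm e^{-N}$.

Now suppose that $N\le Q^{1/5}$. If $N<R$, the probability is $0$. Otherwise $p^{-m}q^{-\bar m}\ge N^4$, so $p^m\le N^{-2}$ or $q^{\bar m}\le N^{-2}$. In the first case, the probability that $G(N,p)$ contains $H[U]$ is at most $(Np^m)^{|U|}\le N^{-2}$. In the second case, apply the same argument to $\overline H$ and the complement of $G(N,p)$. $\blacksquare$

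**Proof of Corollary 4.** (a) If $p\le1/2$, the right side of (10) is at most $Kp^{-m_2(H)}$, provided $C_H$ is large. If $p\ge1/2$, it is at most $Kq^{-m_2(\overline H)-2}$, because $b\ge q/2$. So (10) holds.

The hypothesis forces $K\le N$. Since $m_2(H)\ge1$, it also gives $\min(p,q)\ge K/N$. Thus $pqN^2/R\ge KN/(2R)$, and the bound (11) is at most $\mathrm e^{-N}$ when $C_H$ is large.

(b) The upper bound follows from (a) and $r\le R(H;r)^2$.

For the lower bound we use the 0-statement of Rödl and Ruciński [19]. If $H$ contains a cycle, there is $c_0=c_0(H)>0$ such that, for $p\le c_0N^{-1/m_2(H)}$, with high probability $G(N,p)$ has a 2-colouring with no monochromatic $H$.

Split the edges of $G(N,p)$ at random into $\lfloor r/2\rfloor$ graphs, and use a separate pair of colours on each. This shows that $\kappa(H,r)\ge c_0\lfloor r/2\rfloor$. For bipartite $H$, the Kővári–Sós–Turán theorem [14] gives $R(H;r)=O_H(r^h)$, which settles that case.

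Now let $H=K_h$ and $r\ge4$. Split the vertices into $M=R(K_h;r-2)-1$ nearly equal parts. Colour the edges between parts according to an $(r-2)$-colouring of $K_M$ with no monochromatic $K_h$. Inside the parts use two further colours, by the 0-statement. This gives $\kappa(K_h,r)\ge c_0M^{1/m_2(K_h)}$.

Finally, put $x=R(K_h;j)$. Merging $j$ colours and applying the Erdős–Szekeres bound [12] gives
$$R(K_h;j+1)\le\binom{x+h-2}{h-1}\le x^{h-1}.$$
Applying this twice yields $M+1\ge R(K_h;r)^{1/(h-1)^2}$, as required. $\blacksquare$

**Proof of Corollary 5.** (a) Apply Theorem 1 with $p=1/2$, and use (9) and $R(H;r)\le r^{rh}$.

(b) We first check that $m_2(H)\le\Delta/2+1$. Let $|U|=u\ge3$. If $u\le\Delta+1$, then $\frac{e_H(U)-1}{u-2}\le\frac{u+1}2\le\frac\Delta2+1$. If $u>\Delta+1$, then
$$\frac{e_H(U)-1}{u-2}\le\frac{\Delta u/2-1}{u-2}=\frac\Delta2+\frac{\Delta-1}{u-2}\le\frac\Delta2+1.$$
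The theorem of Chvátal, Rödl, Szemerédi and Trotter [7], which holds for any fixed number of colours, gives $R(H;r)=O_{\Delta,r}(h)$. Theorem 1 with $p=1/h$ now gives
$$R_{\rm ind}(H;r)=O_{\Delta,r}\big(h^3\cdot h^4\cdot h^{\Delta/2+1}\big).$$

(c) Every $s$-uniform hypergraph $F$ on $h$ vertices has
$$m_s(F)\le\max_{s<u\le h}\frac{\binom us}{u-s}\le2h^{s-1}.$$
Apply Theorem 2 with $p=1/2$.

(d) Let $R=R(K_k;r)\ge k\ge3$. Let $C$ be a sufficiently large absolute integer, and put
$$p=R^{-4C},\qquad N=R^{C(2k+3)}.$$
Then $Np^{(k+1)/2}=R^C$, $Np^{(k+2)/2}=R^{-C}$ and $pk\le1$. Since $m_2(K_k)=(k+1)/2$, inequality (12) shows that Theorem 1 applies. So $G(N,p)$ fails to be Ramsey for $K_k$ with probability at most $\exp(-2^{-12}pN^2/R)$.

The expected number of copies of $K_{k+1}$ is at most
$$N^{k+1}p^{\binom{k+1}2}=pN^2\big(Np^{(k+2)/2}\big)^{k-1}\le pN^2R^{-C}.$$
By Harris's inequality [13], decreasing events are positively correlated. Hence $G(N,p)$ is $K_{k+1}$-free with probability at least $\exp(-2pN^2R^{-C})$. For large $C$ this exceeds the failure probability above. So some $K_{k+1}$-free graph on $N$ vertices is Ramsey for $K_k$, and $f(k;r)\le R^{C(2k+3)}$. $\blacksquare$

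## 6. Open questions

Two exponents are not determined here.

1. For a fixed clique, $Np^{m_2}$ must be at least of order $R(K_h;r-2)$, and order $r^{O(1)}R(K_h;r)^4$ suffices. Can the exponent $4$ be replaced by $1$?
2. For fixed $r$ and a fixed non-complete $H$ as in Corollary 4, the property holds when $N^{-1/(m_2(\overline H)+2)}\ll1-p\le1/2$, and fails when $1-p\ll N^{-1/m(\overline H)}$. Where exactly is the upper threshold?
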